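\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ev}{\mathrm{ev}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{qu}[thm]{Question}

\begin{document}

\title[Continuum families near Lagrangian spheres]{Continuum families of
non-displaceable Lagrangians near Lagrangian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
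Let $S$ be a Lagrangian sphere of dimension $n\ge2$, with non-zero rational
homology class, in an arbitrary closed symplectic manifold. We prove that $S$ is
the limit of a one-parameter family of pairwise disjoint non-displaceable
Lagrangians. For $n$ even the homological hypothesis is automatic, the
Lagrangians are copies of $S^1\times S^{n-1}$, and they reach half the radius of
any Weinstein neighbourhood of $S$. The constant $1/2$ is optimal. For $n$ odd
they are products of three odd spheres, hence tori when $n=3$. In particular,
every smooth complete intersection of dimension at least two, other than a linear
space or an odd-dimensional quadric, contains such a continuum.
\end{abstract}

\maketitle

\section{Introduction}

The non-displaceable tori found by Fukaya--Oh--Ohta--Ono in $(\CP^1)^2$
\cite{FO3S2} form an interval, and at one end of it they collapse onto the
anti-diagonal sphere. Sun \cite{Su1} showed that the sphere is responsible for
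this: the same tori are non-displaceable sufficiently close to any Lagrangian
sphere in a closed symplectic $4$-manifold. Similar continua in higher dimensions
were obtained by Vianna in $(\CP^1)^{2m}$ \cite{Vi} and by Cho--Kim--Oh in flag
manifolds \cite{CKO}. Both start from the full potential function in a particular
ambient space.

In every dimension there are natural candidates near a sphere, namely the
generalised Polterovich Lagrangians of $T^*S^n$. They are non-displaceable inside
$T^*S^n$ \cite{AF,OU}, see also \cite{AD,BP}. This need not survive in a closed
manifold, where unknown discs leave the neighbourhood and can obstruct or kill
Floer cohomology. For $n=3$, estimates of their displacement energy are given in
\cite{Su2}. We show that a homological condition on the sphere is enough, in all
dimensions and with no hypothesis on the closed ambient manifold.

\subsection{Results}

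Let $\varrho=2\pi|p|$ on the cotangent bundle of the unit sphere $S^n$, and put
$U_R=\{\varrho<R\}$. For $k+m=n-1$, write
$\R^{n+1}=\R^{k+1}\oplus\R^{m+1}$. Following \cite{OU}, let $P_{k,m}(r)$ be the
set of covectors with $\varrho=r$ that are tangent to a great circle meeting both
$S^k$ and $S^m$. It is a closed Lagrangian, and different values of $r$ give
disjoint Lagrangians.

\begin{thm}\label{thm:main}
Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n\ge4$, and let
$S\subset M$ be a Lagrangian sphere with a Weinstein neighbourhood
$U_R\subset M$.
\begin{enumerate}
\item[(a)] If $n$ is even, then $P_{0,n-1}(r)\cong S^1\times S^{n-1}$ is
non-displaceable in $M$ for all $0<r\le R/2$.
\item[(b)] If $n$ is odd, $[S]\ne0$ in $H_n(M;\Q)$, and $k,m$ are odd, then
$P_{k,m}(r)\cong S^1\times S^k\times S^m$ is non-displaceable in $M$ for all
$0<r\le 2R/3$.
\end{enumerate}
A transverse Hamiltonian image meets the Lagrangian in at least $4$ points in
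case (a), and in at least $8$ points in case (b).
\end{thm}

For the anti-diagonal of $(\CP^1)^2$, part (a) gives the entire interval of tori
of \cite{FO3S2}. For general $4$-manifolds it replaces the unspecified small
radius of \cite{Su1} by the best possible one.

\begin{prp}\label{prp:sharp}
For every even $n$, the constant $1/2$ in (a) cannot be increased. For every odd
$n\ge3$, the hypothesis $[S]\neq0$ in (b) cannot be removed.
\end{prp}

Vanishing cycles provide many examples.

\begin{cor}\label{cor:hyp}
Let $M$ be a smooth hyperplane section of a smooth projective variety $Z$, with
$\dim_\C M=n\ge2$ and $b_n(M)>b_n(Z)$. Then $M$, with the Fubini--Study form,
contains a continuum of pairwise disjoint non-displaceable Lagrangians, which are
tori if $n\le3$. The same holds for every smooth complete intersection of
dimension $n\ge2$ in projective space, other than linear spaces and
odd-dimensional quadrics.
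\end{cor}

The argument leaves the following open.

\begin{qu}
Does (b) hold for all $r<R$? Is a null-homologous sphere with non-zero Floer
cohomology always the limit of a continuum, as it is in the flag threefold
\cite{CKO}?
\end{qu}

The proof uses only the discs of least area. For $n\ge4$ their Maslov index is
larger than $2$, so the usual potential does not see them. They become visible
when one allows bounding cochains and bulk classes of higher degree. In case (a),
a bulk deformation of degree $n$ turns their contribution into the intersection
form of the space of discs through a point. This form is non-degenerate by
Poincar\'e duality, and so the critical point equations remain solvable whatever
the other discs are. In case (b) there is one equation too many. A class dual to
$S$ then forces a relation among the equations, to all orders in the area.

Write $\Lambda$ for the Novikov field of series $\sum a_iT^{\lambda_i}$ with
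$a_i\in\C$, $\lambda_i\in\R$, $\lambda_i\to\infty$. It is algebraically closed.
The conditions $\lambda_i\ge0$ and $\lambda_i>0$ define $\Lambda_0$ and
$\Lambda_+$.

\begin{thm}\label{thm:floer}
Let $L$ be one of the Lagrangians of Theorem \ref{thm:main}, with $r<R/2$ in case
(a) and $r<2R/3$ in case (b). There are a spin structure, a bulk deformation
$\mathfrak b\in H^n(M;\Lambda_+)$, which is zero in case (b), and a weak bounding
cochain $b$ such that
\[ HF(L,(\mathfrak b,b);\Lambda_0)\cong H^*(L;\Lambda_0). \]
Moreover $L$ is heavy for the partial symplectic quasi-state
$\zeta^{\mathfrak b}_1$ of \cite{FO3Sp}.
\end{thm}

For $n=2$, non-vanishing was proved in \cite{Su1} for rational $\omega$ and small
$r$.

Here is the plan. Section \ref{sec:floer} proves a criterion for non-vanishing of
Floer cohomology in terms of the discs of least area. Section \ref{sec:area}
shows that these discs stay in the Weinstein neighbourhood, and Section
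\ref{sec:lag} computes them. Section \ref{sec:proof} deduces the two theorems,
and Section \ref{sec:ex} proves Corollary \ref{cor:hyp} and Proposition
\ref{prp:sharp}.

\section{Floer cohomology and the leading potential}\label{sec:floer}

Let $L\subset M$ be a closed spin Lagrangian and $J$ a compatible almost complex
structure. We use the operators
$\q_{\ell,j,\beta}\colon\Omega(M)^{\otimes\ell}\otimes\Omega(L)^{\otimes j}\to\Omega(L)$
of Fukaya--Oh--Ohta--Ono \cite[\S3.8]{FO3Book}, \cite[\S17]{FO3Sp}. They pull
forms back to the space of stable discs in the class $\beta$ with $\ell$ interior
and $j+1$ boundary marked points, push forward by the evaluation $\ev_0$, and
divide by $\ell!$. We need the following facts.

\begin{enumerate}
\item[(F1)] Let $\eta$ be a closed form of even degree on $M$ that vanishes near
$L$. The maps
$\m_j=\sum_{\ell,\beta}T^{\omega(\beta)}t^\ell\,\q_{\ell,j,\beta}(\eta^{\otimes\ell};\,\cdot\,)$
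form a $\Z/2$-graded curved $A_\infty$ structure with strict unit $1$. Its area
zero part is the de Rham algebra, up to the usual signs. Only classes represented
by stable discs contribute, and their areas generate a discrete monoid.
\item[(F2)] For $b$ odd, let $\m^b_j$ be obtained by inserting $b$ in all
possible ways. One calls $b$ a weak bounding cochain if $\m_0^b=W\cdot1$ for a
scalar $W$. Then $\m_1^b$ is a differential, with cohomology $HF$, and it obeys
the Leibniz rule for $\m_2^b$. If $t=0$ and $\eta'$ is any closed form on $M$,
then
$\q^b(\eta')=\sum_{j,\beta}T^{\omega(\beta)}\q_{1,j,\beta}(\eta';b,\dots,b)$ is
an $\m_1^b$-cocycle \cite[(17.18)]{FO3Sp}.
\item[(F3)] Summation over trees transfers $\m$ to the harmonic forms of any
metric on $L$. The result is the unital canonical model. It comes with a unital
$A_\infty$ quasi-isomorphism $\mathfrak f$ to the de Rham model, which carries
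weak bounding cochains to weak bounding cochains and preserves $HF$
\cite[\S5.4]{FO3Book}.
\item[(F4)] If $t$ and $b$ have coefficients in $\Lambda_+$, a transverse
Hamiltonian image of $L$ meets $L$ in at least
$\dim_\Lambda HF\otimes\Lambda$ points \cite[Theorem G]{FO3Book},
\cite[Theorem 2.5]{FO3II}. If $HF\otimes\Lambda\neq0$, then $L$ is
$\zeta_1^{t\eta}$-heavy \cite[Theorem 1.6]{FO3Sp}.
\end{enumerate}

\begin{ass}\label{ass}
$L$ is $S^1\times S^{n_1}$ or $S^1\times S^{n_1}\times S^{n_2}$, with $n_i$ odd.
The least area of a non-constant stable disc is $a$. Every stable disc of area
$a$ is a smooth regular disc, whose boundary winds once around the first factor.
These discs form a closed manifold $\cM$, and $\ev_0\colon\cM_1\to L$ is a
submersion, where $\cM_1\to\cM$ is the circle bundle of boundary points.
\end{ass}

Give $L$ a product of round metrics. The harmonic forms then make up an exterior
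algebra $H$, generated by the normalised volume forms $e_0,e_1$ (and $e_2$) of
the factors. Put $b_0=\sum x_ie_i$, with formal variables $x_i$. With two factors
we keep the bulk parameter and set $\cO=\C[[x_0,x_1,t]]$. With three factors we
take $t=0$ and set $\cO=\C[[x_0,x_1,x_2]]$. Let $\cO_T$ be the ring of series
$\sum s_iT^{\lambda_i}$ with $s_i\in\cO$ and $0\le\lambda_i\to\infty$. Its
elements can be evaluated at points of $\Lambda_+^3$. We write $\equiv$ for
equality modulo positive powers of $T$, and $\partial_i=\partial/\partial x_i$.

For a form $e$ on $L$, let $\tau e$ be the form on $\cM$ given by integrating $e$
along the boundaries of the discs. For a form $\eta$ on $M$, let $\tau\eta$ be
given by integrating over the discs. These forms are closed if $e$ is closed,
respectively if $\eta$ is closed and vanishes near $L$. We keep the same notation
for their pull-backs to $\cM_1$.

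With marked points added, discs of area $a$ degenerate only by constant bubbles.
So the moduli spaces of area at most $a$ need no perturbation, and on them the
operators $\q$ are ordinary fibre integrals, as in \cite{ST}. Up to a null set,
the extra marked points range over $\D^\ell$ times a $j$-simplex. Since $b_0$ is
odd, its iterated integral over the simplex is $(\tau b_0)^j/j!$. Thus the
coefficient of $T^a$ in $\m_0^{b_0}$ is
\begin{equation}\label{eq:exp}
(\ev_0)_*\exp(\tau b_0+t\,\tau\eta).
\end{equation}
This is the usual proof of the divisor axiom, which uses only the parities of
$b_0$ and $\eta$.

From now on $\m$ denotes the canonical model on $H\otimes\cO_T$. Its area zero
part is just the wedge product, and its area $a$ part is the harmonic projection
of the de Rham one. Indeed, the Hodge homotopy kills products of harmonic forms,
and a form in its image, wedged with a harmonic form, has harmonic projection
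zero. So trees with several vertices contribute nothing up to area $a$.

\begin{ass}\label{ass2}
The cohomology class of \eqref{eq:exp} is a multiple of $1$.
\end{ass}

As $\tau e_0=1$, this class is $e^{x_0}w\cdot1$, where
\begin{equation}\label{eq:w}
w=\int_F\exp\Big(\sum_{i\ge1}x_i\,\tau e_i+t\,\tau\eta\Big)
\end{equation}
and $F$ is a fibre of $\ev_0$. We call $w$ the \emph{leading potential}. It is a
series in two variables, either $(x_1,t)$ or $(x_1,x_2)$.

\begin{prp}\label{prp:crit}
Suppose that Assumptions \ref{ass} and \ref{ass2} hold, and that the origin is a
non-degenerate critical point of $w$ with $w(0)=0$. Suppose also one of the
following.
\begin{enumerate}
\item[(I)] $L$ has two factors and $\partial_1^2w(0)\neq0$.
\item[(II)] $L$ has three factors, and there is a closed form $\eta'$ of odd
degree on $M$, vanishing near $L$, such that the class $(\ev_0)_*\tau\eta'$ has
non-zero $e_0$-coefficient.
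\end{enumerate}
Then there are $t\in\Lambda_+$, with $t=0$ in case (II), and a weak bounding
cochain $b\in H\otimes\Lambda_+$ for which $\m_1^b=0$.
\end{prp}

Discs of negative Maslov index may be present, so we first have to construct weak
bounding cochains.

\begin{lem}\label{lem:mc}
Under the hypotheses of Proposition \ref{prp:crit} there is an odd
$b\in H\otimes\cO_T$ with $b\equiv b_0$ and $\m_0^b=T^aW\cdot1$, where
$W\equiv e^{x_0}w$.
\end{lem}

\begin{proof}
Let $b\equiv b_0$ be odd. Since $H$ is graded commutative, $\m_0^b$, $\m_1^b$ and
$\m_3^b$ are divisible by $T^a$. We have $T^{-a}\m_1^b\equiv\delta$ for an
$\cO$-linear map $\delta$ that does not depend on $b$. The $A_\infty$ relation
with two inputs, read at order $T^a$, says that $\delta$ is an odd derivation of
$H\otimes\cO$. Differentiating $\m_0^{b_0}$ gives
$\delta e_i=\partial_i(e^{x_0}w)$. So $\delta$ is the Koszul differential of
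these partial derivatives.

In case (I) the elements $x_0,w,\partial_1w$ form a system of parameters of
$\cO$. In case (II) the elements $x_0,\partial_1w,\partial_2w$ do. In both cases
two of the at most three partial derivatives form a regular sequence. Hence the
Koszul homology vanishes in exterior degree $2$ \cite[Theorem 17.4]{Ei}.

The even element $\m_0^b$ is a multiple of $1$ plus a term $O$ of exterior degree
$2$. If $O\ne0$, let $T^\lambda o$ be its lowest term. Assumption \ref{ass2}
gives $\lambda>a$. From $\m_1^b(\m_0^b)=0$ and $\m_1^b(1)=0$ we get $\delta o=0$.
So $o=\delta o'$ with $o'$ of exterior degree $3$, and replacing $b$ by
$b-T^{\lambda-a}o'$ increases $\lambda$. Start with $b_0$ and iterate. The
exponents $\lambda-a$ stay in the discrete monoid generated by the numbers
$\omega(\beta)-a$, for $\beta$ represented by a non-constant stable disc.
Therefore the process converges.
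\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:crit}]
Take $b$ and $W$ from Lemma \ref{lem:mc}, and put
$\hat e_i=\partial_ib\equiv e_i$. Differentiating $\m_0^b=T^aW\cdot1$ gives
\[ \m_1^b(\hat e_i)=T^a\,\partial_iW\cdot1. \]
With products taken by $\m_2^b$, the elements $1$, $\hat e_i$,
$\hat e_i\hat e_j$ for $i<j$, and $(\hat e_0\hat e_1)\hat e_2$ if there are three
factors, form a basis of $H\otimes\cO_T$. By the Leibniz rule, $\m_1^b$ vanishes
at every common zero of the $\partial_iW$. We find such a zero in $\Lambda_+^3$
with $x_0=0$. Fix $\epsilon>0$ such that $T^\epsilon$ divides $W-e^{x_0}w$.

\emph{Case (I).} At $x_0=0$ we have $\partial_0W\equiv w$ and
$\partial_1W\equiv\partial_1w$. Since $\partial_1^2w(0)\ne0$, Weierstrass
preparation solves $\partial_1W=0$ by $x_1=g(t)$, with
$g\in(T^\epsilon,t)\subset\Lambda_0[[t]]$. Modulo $T^\epsilon$, the series
$\partial_0W(0,g(t),t)$ equals $ct^2+\cdots$, and $c\neq0$ because the Hessian of
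$w$ is non-degenerate. By Weierstrass preparation again, this series is a unit
times a monic quadratic polynomial whose other coefficients lie in $\Lambda_+$.
Its roots lie in $\Lambda_+$, and either of them will do.

\emph{Case (II).} Hensel's lemma gives a solution $(0,x_1,x_2)\in\Lambda_+^3$ of
$\partial_1W=\partial_2W=0$. We show that the remaining equation follows from
these two.

Apply (F2) in the de Rham model, to $\eta'$ and the weak bounding cochain
$\mathfrak f_*b\equiv b_0$. The resulting cocycle is divisible by $T^a$, because
$\eta'$ vanishes near $L$. Divide by $T^a$ and pass to the canonical model by the
quasi-isomorphism $\mathfrak f_1^b$, which is congruent to the inclusion of $H$.
We obtain an odd $\m_1^b$-cocycle
\[ c=c_0\hat e_0+c_1\hat e_1+c_2\hat e_2+c_3(\hat e_0\hat e_1)\hat e_2,
\qquad c_i\in\cO_T, \]
whose constant term in $x$ and $T$ is the class $\pm(\ev_0)_*\tau\eta'$. Thus
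$c_0$ is a unit. The differential of the triple product lies in the span of the
$\hat e_i\hat e_j$. So the coefficient of $1$ in $\m_1^b(c)=0$ reads
\[ c_0\,\partial_0W+c_1\,\partial_1W+c_2\,\partial_2W=0. \]
Hence $\partial_0W$ also vanishes at our solution.
\end{proof}

Solving for the bulk parameter, as in (I), is the strategy of \cite{FO3S2,Su1}.
Ambient classes were used to force the vanishing of Floer differentials in
\cite[Theorem H]{FO3Book}. In (II), by contrast, the ambient class restricts to
zero on $L$ and acts only through the discs.

\section{An area lemma}\label{sec:area}

Let $X=\{z\in\C^{n+1}: z\cdot z=1\}$, where $z\cdot z=\sum z_j^2$. Put
$d^cf=-df\circ i$ and $\lambda_0=\frac14d^c|z|^2$. The map
\[ z=\xi+i\upsilon\longmapsto(q,p)=(\xi/|\xi|,\,-|\xi|\upsilon) \]
identifies $(X,\lambda_0)$ with $(T^*S^n,p\,dq)$. Under it $S$ is the real locus
and $\varrho=\pi\sqrt{|z|^4-1}$.

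\begin{lem}\label{lem:area}
Let $L\subset\{\varrho=r\}\subset U_R\subset M$ be a Lagrangian and let
$0<E<R-r$. There is a compatible $J$ on $M$, equal to the complex structure of
$X$ near $\{\varrho\le r\}$, such that every stable disc with boundary on $L$ and
area at most $E$ lies in $\{\varrho\le r\}$.
\end{lem}

\begin{proof}
On $X\setminus S$ consider the contact form
$\alpha=\lambda_0/\varrho=\frac1{4\pi}d^c\operatorname{arccosh}|z|^2$. The form
$d\varrho\wedge\alpha$ is a positive multiple of $d|z|^2\wedge d^c|z|^2$, so it
is a semi-positive $(1,1)$-form. The $(1,1)$-form $d\alpha$ has the Liouville and
Reeb fields in its kernel, and equals $d\lambda_0/\varrho$ on the complementary
complex subspace $\ker d\varrho\cap\ker\alpha$. So it is semi-positive too.
Consequently, if $h\colon[0,\infty)\to[0,R)$ is a diffeomorphism equal to the
identity near $0$, then
\[ \omega_h=d(h(\varrho)\alpha)=h'\,d\varrho\wedge\alpha+h\,d\alpha \]
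is a K\"ahler form on $X$. Rescaling the cotangent fibres gives a
symplectomorphism $\Phi_h\colon(X,\omega_h)\to U_R$.

Choose $r'>r$ and $\epsilon\in(0,1)$ with $(1-\epsilon)(R-r'-2\epsilon)>E$. Let
$K$ be large, as specified below, and put $s_1=\pi(K^2+K+1)^2$ and $s_2=s_1+1$.
Choose $h$ equal to the identity on $[0,r']$, with $h(s_1)\le r'+\epsilon$ and
$h(s_2)\ge R-\epsilon$. Let $J$ be any compatible structure for which $\Phi_h$ is
holomorphic on $\{\varrho\le s_2\}$.

Suppose that a stable disc of area at most $E$ leaves $\Phi_h\{\varrho<s_2\}$.
Let $C$ be its part inside this set, viewed as a complex curve in $\C^{n+1}$. For
regular values $s\in(r,s_2)$ put $\nu(s)=\int_{C\cap\{\varrho=s\}}\alpha$. This
is non-decreasing in $s$, since $d\alpha\ge0$. We bound it from below by a
version of Lelong's monotonicity argument.

By connectedness $C$ contains a point $z_*$ with $|z_*|=K$. Let $B$ be a ball
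centred at $z_*$, of radius $K'\in[K^2,K^2+1]$, whose boundary is transverse to
$C$. For large $K$ we have $\{\varrho\le r'\}\subset B\cap X\subset\{\varrho<s_1\}$.
The function $\psi=\frac1{4\pi}\log|z-z_*|^2$ is subharmonic on $C$, and
$dd^c\psi$ has mass at least $1$ at $z_*$. Fix a cut-off function
$\chi(\varrho)\ge0$, equal to $0$ near $\{\varrho\le r\}$ and to $1$ on
$\{\varrho\ge r'\}$. On the support of $d\chi$, the curve has Euclidean area at
most $E$ and $|d\psi|=O(1/K)$. Stokes' theorem gives
\[ \int_{C\cap\partial B}d^c\psi=\int_{C\cap B}d(\chi\,d^c\psi)\ge1-c/K, \]
where $c$ is independent of $K$, $h$ and $C$. On $\partial B$, the form
$\pi K'^2d^c\psi$ differs from $\lambda_0$ by an exact form. Take a regular value
$s<s_1$ with $B\cap X\subset\{\varrho<s\}$. As $d\lambda_0\ge0$ on $C$,
\[ s\,\nu(s)\ge\int_{C\cap\partial B}\lambda_0\ge\pi K^4(1-c/K). \]
If $K$ was chosen large enough, it follows that $\nu\ge1-\epsilon$ on
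$[s_1,s_2)$. The area of the disc is then at least
\[ \int_{s_1}^{s_2}h'(s)\nu(s)\,ds\ge(1-\epsilon)(R-r'-2\epsilon)>E, \]
a contradiction. So the disc is a holomorphic stable disc in $X$, and the maximum
principle confines it to $\{\varrho\le r\}$.
\end{proof}

\section{The Lagrangians $P_{k,m}(r)$}\label{sec:lag}

\subsection{Discs of least area}

Write $z=(z',z'')\in\C^{k+1}\times\C^{m+1}$. The Lagrangian $L=P_{k,m}(r)$ is the
intersection of $\{\varrho=r\}$ with the zero level of the moment map of
$G=SO(k+1)\times SO(m+1)$ \cite[\S3.1]{BP}. On that level, $z'$ and $z''$ are
complex multiples of real vectors. Put $\sigma=\sqrt{1+r^2/\pi^2}$. We use a
holomorphic $G$-invariant function $f\colon X\to\C$ and an ellipse $\gamma$:
\begin{align*}
\text{case (a):}\quad& f=z', & \gamma&=\{|\zeta|^2+|1-\zeta^2|=\sigma\},\text{ with foci }\pm1;\\
\text{case (b):}\quad& f=z'\cdot z', & \gamma&=\{|\zeta|+|1-\zeta|=\sigma\},\text{ with foci }0,1.
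\end{align*}
In both cases $f\colon L\to\gamma$ is a fibration whose fibres are the
$G$-orbits. Let $\Gamma$ be the closed region bounded by $\gamma$. Put $a=r$ in
case (a) and $a=r/2$ in case (b).

\begin{lem}\label{lem:reg}
A non-constant holomorphic stable disc in $(X,L)$ has area at least $a$. Those of
area $a$ are the holomorphic sections of $f$ over $\Gamma$ with boundary on $L$.
They are regular, and $\ev_0\colon\cM_1\to L$ is a submersion.
\end{lem}

\begin{proof}
The closed form $\lambda_0|_L$ vanishes on the $G$-orbits and has integral $r$
along a lifted great circle. Such a circle covers $\gamma$ once in case (a) and
twice in case (b). So a holomorphic disc $u$ has area $a\deg(f\circ u)$. As $X$
has no holomorphic spheres, the first two claims follow.

The Lie algebras of $G$ and $\mathrm{Aut}(\D)$ give holomorphic sections of
$(u^*TX,u^*TL)$ whose values span $TL$ at every boundary point. So $\ev_0$ is a
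submersion. Split this bundle pair into line bundle pairs \cite{Oh}. Each summand
has a non-zero section, hence non-negative Maslov index, hence no cokernel.
Similar uses of symmetry appear in \cite{EL} and \cite[\S3]{Vi}.
\end{proof}

Below, $I$ is an orthogonal complex structure on an even-dimensional Euclidean
space, and $N=\{v+iIv\}$ is the associated subspace of the complexification. It
is a complex subspace on which $z\cdot z=0$, and it contains no non-zero real or
purely imaginary vector. The classes and cycles we consider lie in
$\{\varrho\le r\}$, which is both a subset of $M$ and a deformation retract of
$X$.

\subsection{The leading potential for $n$ even}

We have $S\cdot S=\pm2$ and $L\cap S=\emptyset$. Hence $[S]\ne0$ in $H_n(M;\R)$
and $[L]=0$ in $H_n(X;\R)$. So there is a closed real $n$-form $\eta$ on $M$ that
vanishes near $L$ and has $\int_S\eta=1$. We use the bulk deformation $t\eta$.

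\begin{prp}\label{prp:even}
For a suitable spin structure, Assumption \ref{ass2} holds, the origin is a
non-degenerate critical point of $w(x_1,t)$ with value $0$, and
$\partial_1^2w(0)\ne0$.
\end{prp}

\begin{proof}
The class \eqref{eq:exp} is even, so it lies in $H^0\oplus H^n$. Its top
component is the integral over $\cM_1$ of a form pulled back from $\cM$, which is
zero. This is Assumption \ref{ass2}.

Let $\varphi\colon\D\to\Gamma$ be the odd Riemann map with
$\varphi(\pm\kappa)=\pm1$, where $0<\kappa<1$. Write
\[ 1-\varphi^2=g^2\Delta,\qquad \Delta(\zeta)=(\zeta^2-\kappa^2)(1-\kappa^2\zeta^2), \]
with $g$ holomorphic and nowhere zero. For $\zeta=e^{i\theta}$ we have
$\Delta/\zeta^2=1+\kappa^4-2\kappa^2\cos2\theta>0$. So $z''/(g\zeta)$ is a
non-zero real vector on $L$. Its direction, together with $\theta$, identifies
$L$ with $S^1\times S^{n-1}$.

The discs of area $a$ are the maps $(\varphi,gy)$, where $y\colon\D\to\C^n$ is
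holomorphic, $y\cdot y=\Delta$, and $y/\zeta$ is real on the boundary. The last
condition means that on the boundary
\[ y/\zeta=A+B\cos\theta+C\sin\theta,\qquad A,B,C\in\R^n. \]
The equation $y\cdot y=\Delta$ then says that $A,B,C$ are mutually orthogonal and
\[ |A|^2+|B|^2=(1-\kappa^2)^2,\qquad |A|^2+|C|^2=(1+\kappa^2)^2. \]
In particular $C\neq0$. Put $v_\pm=(A\pm B)/(1-\kappa^2)$ and $q=C/|C|$. This
identifies $\cM$ with the manifold of triples of unit vectors $(q,v_+,v_-)$ with
$q\perp v_\pm$. The fibre $F$ of $\ev_0$ over the point $(0,v)$ is $\{v_+=v\}$.
Via $q$, it is an $S^{n-2}$-bundle over $S^{n-2}$, and it has two disjoint
sections $F_\pm=\{v_-=\pm v\}$.

\emph{Suppose $n\ge4$.} We compute periods. On $F_+$ we have $B=0$, so the
boundaries of the discs stay in the hemisphere around $v$. On $F_-$ we have
$A=0$, and a generic point of $S^{n-1}$ is hit twice, at $(\theta,q)$ and
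$(-\theta,-q)$. The two points have the same sign, because $n$ is even. Thus
\[ \int_{F_+}\tau e_1=0,\qquad\int_{F_-}\tau e_1=\pm2. \]

The discs of $F_+$ sweep out a class $\Sigma\in H_n(X,L;\R)$. By the first
equality $\partial\Sigma=0$, so $\Sigma=d\,[S]$ for some $d\in\R$. The
submanifold $\{1\}\times N$ is closed in $X$ and disjoint from $L$. A disc of
$F_+$ can meet it only at $\zeta=\kappa$. There $|C|=2\kappa$ gives
$y(\kappa)=\kappa(1-\kappa^2)(v+iq)$, which lies in $N$ exactly when $q=Iv$. The
intersection is transverse, since $\varphi'(\kappa)\ne0$ and no non-zero vector
$i\dot q$ lies in $N$. Hence $\Sigma\ne0$, and
\[ \int_{F_+}\tau\eta=d\neq0. \]

The period matrix of $(\tau e_1,\tau\eta)$ on $(F_+,F_-)$ is therefore
invertible. So $F_\pm$ is a basis of the two-dimensional space $H_{n-2}(F;\R)$.
This basis is orthogonal for the intersection form, so $F_\pm\cdot F_\pm\ne0$ by
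Poincar\'e duality. With $d'=\int_{F_-}\tau\eta$, formula \eqref{eq:w} becomes
\[ w=\frac12\int_F(x_1\tau e_1+t\,\tau\eta)^2
=\frac{(d\,t)^2}{2\,F_+\cdot F_+}+\frac{(d't\pm2x_1)^2}{2\,F_-\cdot F_-}, \]
which has the required properties.

\emph{Suppose $n=2$.} Now $F$ consists of four discs. Their classes are $\beta$,
$\beta+D_+$, $\beta+D_-$ and $\beta+D_++D_-$, where $D_\pm$ are the Lefschetz
thimbles of $f$ ending on a common fibre circle of $L$, and $D_+-D_-=\pm[S]$. For
the standard spin structure all four count with the same sign
\cite[Lemma 2.19]{LM}, \cite[\S2.1]{AD}. Changing the spin structure by
$s\in H^1(L;\Z/2)$ multiplies the sign of a disc $u$ by $(-1)^{s(\partial u)}$
\cite{Cho}. Make this change along the fibre circle. Then $w$ is a unit times
\[ (1-e^{\xi_+})(1-e^{\xi_-}),\qquad \xi_\pm=x_1+t\int_{D_\pm}\eta. \]
Since $\xi_+-\xi_-=\pm t$, the conclusion follows.
\end{proof}

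\subsection{The leading potential for $n$ odd}

Fix $\zeta_0\in\gamma$. Let $\varphi_1,\varphi_2\colon\Gamma\to\D$ be the Riemann
maps with $\varphi_1(0)=0$, $\varphi_2(1)=0$ and $\varphi_j(\zeta_0)=1$. Write
$\zeta=g_1^2\varphi_1$ and $1-\zeta=g_2^2\varphi_2$, with $g_j$ holomorphic and
nowhere zero. On $\gamma$ write $\varphi_j=e^{2i\theta_j}$, with
$\theta_j\in\R/\pi\Z$. Since $k+1$ and $m+1$ are even, we can identify
$\gamma\times S^k\times S^m$ with $L$ by
\[ (\zeta,v_1,v_2)\longmapsto
\big(g_1e^{i\theta_1}e^{\theta_1I}v_1,\ g_2e^{i\theta_2}e^{\theta_2I}v_2\big). \]

A section of $f$ is a pair $(g_1y_1,g_2y_2)$ with $y_j\cdot y_j=\varphi_j$. The
boundary condition says that $e^{-i\theta_j}y_j$ is real on $\gamma$. Hence
\[ y_j=\tfrac12(p_j+iq_j)+\tfrac12(p_j-iq_j)\varphi_j, \]
where $(p_j,q_j)$ is a real orthonormal pair. So $\cM=V_k\times V_m$, where $V_k$
is the manifold of orthonormal pairs in $\R^{k+1}$. Along the boundary of the
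disc,
\[ v_j=v(p_j,q_j,\theta_j),\qquad v(p,q,\theta)=e^{-\theta I}(p\cos\theta+q\sin\theta). \]
If $q_j=Ip_j$, then $v_j=p_j$ is constant. The discs with this property for both
$j$ fill $L$, so $[L]=0$ in $H_n(X)$.

\begin{lem}\label{lem:deg}
Let $k$ be odd and fix $p\in S^k$. The map
$S^{k-1}\times\R/\pi\Z\to S^k$, $(q,\theta)\mapsto v(p,q,\theta)$, takes the
value $-p$ exactly once, at a regular point. In particular its degree is $\pm1$.
\end{lem}

\begin{proof}
The equation is $p\cos\theta+q\sin\theta=-p\cos\theta-Ip\sin\theta$. Pairing with
$p$ gives $\theta=\pi/2$, and then $q=-Ip$. At this point the differential sends
$\partial_\theta$ to $2Ip$, and $\dot q\in\{p,Ip\}^\perp$ to $-I\dot q$. It is
invertible.
\end{proof}

\begin{prp}\label{prp:odd}
For a suitable spin structure, Assumption \ref{ass2} holds and $w=\pm x_1x_2$ up
to terms of higher order. If $[S]\ne0$ in $H_n(M;\Q)$, there is a form $\eta'$ as
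in Proposition \ref{prp:crit}(II).
\end{prp}

\begin{proof}
The class $\tau e_1$ is pulled back from $H^{k-1}(V_k)$. The real cohomology of
$V_k$ is that of $S^k\times S^{k-1}$, so $[\tau e_1]^2=0$ if $k>1$. The same
holds for $\tau e_2$. Thus $[\exp\tau b_0]$ has no component of degree above
$k+m-2$. Over a point $(\zeta_0,v_1,v_2)$ the fibre of $\ev_0$ is
\[ F=\{p_1=v_1,\ p_2=v_2\}=S^{k-1}\times S^{m-1}, \]
which has dimension $k+m-2$. This proves Assumption \ref{ass2}.

If $k,m>1$, Lemma \ref{lem:deg} gives $w=\pm x_1x_2$. If $k=1<m$, then $F$ has
two components $q_1=\pm Ip_1$, on which $\tau e_1$ equals $0$ and $\pm1$.
Changing the spin structure along $S^k$ changes their relative sign, so we can
arrange that $w=\pm(1-e^{\pm x_1})x_2$. The case $m=1<k$ is symmetric. If
$k=m=1$, the four discs of $F$ have the same sign for the standard spin structure
\cite{CPU}, \cite[\S2.2]{AD}. After changing it along both fibre circles we get
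$w=\pm(1-e^{\pm x_1})(1-e^{\pm x_2})$.

For the last claim, let $Y=N\times Y''\subset f^{-1}(0)$, where
$N\subset\C^{k+1}$ and $Y''$ is a cotangent fibre of
$\{z''\cdot z''=1\}\cong T^*S^m$. Then $Y$ is an $n$-dimensional submanifold,
closed in $X$ and disjoint from $L$. It meets $S$ transversely in one point.
Orient it so that the intersection number is $1$.

Choose a closed $n$-form $\eta'$ on $M$ with $\int_S\eta'=1$. As $[L]=0$, we can
assume that it vanishes near $L$. Its class in $H^n(X,L;\R)$ differs from the
Poincar\'e dual of $Y$ by the coboundary of a class in $H^{n-1}(L;\R)$. We remove
the difference by adding $d\xi$, where $\xi$ is closed near $L$ and supported in
a tubular neighbourhood of $L$.

Every disc of $\cM$ crosses $f^{-1}(0)$ once, transversely, at a smooth point.
Hence $[\tau\eta']$ is Poincar\'e dual to the locus of discs with $z'(0)\in N$
and $z''(0)\in Y''$. Since $z'(0)$ is a fixed non-zero multiple of $p_1+iq_1$,
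the first condition cuts out $\{q_1=Ip_1\}$, transversely. For the second, move
$\zeta$ from $0$ to $\zeta_0$ inside $\Gamma\setminus\{1\}$. The maps
$z''(\zeta)/\sqrt{1-\zeta}\colon V_m\to T^*S^m$ form a homotopy from $z''(0)$ to
$\pm p_2$. So, up to sign, $[\tau\eta']$ is dual to
\[ \cM_Y=\{q_1=Ip_1\}\times\{p_2=\mathrm{const}\}\cong S^k\times S^{m-1}. \]

The class $(\ev_0)_*\tau\eta'$ has degree $(n-2)-\dim F=1$, and its
$e_0$-coefficient is its period on $\gamma\times\{\mathrm{pt}\}$. Up to sign,
this is the degree of
\[ \cM_Y\times\gamma\longrightarrow S^k\times S^m,\qquad
(p_1,q_2,\zeta)\longmapsto\big(p_1,\ v(p_2,q_2,\theta_2)\big). \]
By Lemma \ref{lem:deg} this map has a regular value with a single preimage. So
the coefficient is $\pm1$, for any orientation of the components.
\end{proof}

\section{Proof of Theorems \ref{thm:floer} and \ref{thm:main}}\label{sec:proof}

The inequalities $r<R/2$ in case (a) and $r<2R/3$ in case (b) both say that
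$a<R-r$. Take $J$ from Lemma \ref{lem:area} with $E=a$. The stable discs in $M$
of area at most $a$ are then exactly those of Section \ref{sec:lag}, so
Assumption \ref{ass} holds by Lemma \ref{lem:reg}. Propositions \ref{prp:even}
and \ref{prp:odd} supply the other hypotheses of Proposition \ref{prp:crit}, with
(I) in case (a) and (II) in case (b). We obtain $\mathfrak b=t[\eta]$,
respectively $\mathfrak b=0$, and a weak bounding cochain $b$ with $\m_1^b=0$.
Heaviness follows from (F4). This proves Theorem \ref{thm:floer}.

By (F4) again, Theorem \ref{thm:main} holds whenever $a<R-r$. At the endpoint
$a=R-r$, suppose that a Hamiltonian diffeomorphism $\phi$ makes
$\phi(P_{k,m}(r))$ transverse to $P_{k,m}(r)$, possibly with empty intersection.
Transversality and the number of intersection points persist when $r$ is
decreased slightly. So the same lower bound holds at the endpoint. \qed

\section{Hyperplane sections and the quadric}\label{sec:ex}

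\begin{proof}[Proof of Corollary \ref{cor:hyp}]
The kernel of $H_n(M;\Q)\to H_n(Z;\Q)$ is non-zero by hypothesis. It is spanned
by the vanishing cycles of a Lefschetz pencil \cite{La}, and these are Lagrangian
spheres \cite[\S16]{Se}. One of them has non-zero class, so Theorem
\ref{thm:main} applies.

By Moser's theorem, a smooth complete intersection $M$ may be assumed generic.
Let $Z$ be obtained by omitting one equation of degree $d\ge2$, and embed $Z$ by
the Veronese map of degree $d$. By the Lefschetz hyperplane theorem,
$b_n(M)-b_n(Z)$ is the dimension of the primitive cohomology of $M$. Among
non-linear complete intersections, this vanishes only for odd-dimensional
quadrics.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:sharp}]
We use the reduction argument of \cite{BP}. The symplectic cut of $T^*S^n$ at
$\varrho=R$ is the quadric $Q^n$, and it contains $U_R$ \cite{OU}. Remove $S$
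from the zero level of the moment map of $SO(n)$. What remains is a coisotropic
submanifold, fibred by the orbits $S^{n-1}$ over an open disc of area $R$. The
Lagrangian $P_{0,n-1}(r)$ lies over a circle enclosing area $R-r$. If $r>R/2$, a
compactly supported Hamiltonian of the disc displaces this circle. Its pull-back
to the coisotropic submanifold, extended to $Q^n$, displaces $P_{0,n-1}(r)$.

For $n=2j+1$, the graph of the Hopf map is a Lagrangian sphere in
$\C^{j+1}\times\overline{\CP}{}^j$ \cite{ALP}. A cut-off translation displaces a
neighbourhood of it, and hence displaces $P_{k,m}(r)$ for all small $r$.
Embedding a large ball of $\C^{j+1}$ in a projective space gives a closed
example.
\end{proof}

\end{document}
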